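# The Shannon capacity of a graph is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an integer $k$ such that no algorithm decides, given a finite graph with independence number $k$, whether its Shannon capacity exceeds $k$. The problem is equivalent to the halting problem, and it is PSPACE-hard under polynomial-time reductions. This answers a question of Alon and Lubetzky. As a consequence, the first power at which the independence series of a graph increases is not bounded by any computable function of the number of vertices.

## 1. Introduction

The Shannon capacity [21] of a graph $G$ is $\Theta(G)=\sup_t\alpha(G^{\boxtimes t})^{1/t}$, where $G^{\boxtimes t}$ is the $t$-th strong power. Alon and Lubetzky [1] showed that the *independence series* $\alpha(G^{\boxtimes t})^{1/t}$ can jump at arbitrarily prescribed places. Their graphs have size exponential in the jump indices. They noted that computing $\Theta$ was not known to be NP-hard, and asked:

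> Is the problem of deciding whether the Shannon Capacity of a given graph exceeds a given value decidable?

**Previous results.** The main upper bounds on $\Theta$ are those of Lovász [18] and Haemers [13], with the fractional form of the latter [4, 7]. Zuiddam [23] gave a dual characterization of $\Theta$, which does not supply an algorithm. A theorem of Bohman and Holzman [6] implies that $\Theta(G)\le2$ exactly when $\overline G$ is bipartite, so the threshold 2 is decidable in polynomial time.

Boche and Deppe [5] proved that zero-error capacity is not a computable function of a channel's *real transition probabilities*, and left the case of a given graph open. The question above was still described as a major open problem in July 2026 [14]. To our knowledge, NP-hardness was also open.

**Theorem 1.** *There is an integer $k$ for which the following problem is undecidable:*

$$\text{given a graph }G\text{ with }\alpha(G)=k,\quad\text{is }\Theta(G)>k\,?$$

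*The problem is many-one equivalent to the halting problem. It is also PSPACE-hard, and hence NP-hard, under polynomial-time many-one reductions.*

**Corollary 2.** *For every computable function $f$ there is a graph $G$, on $n$ vertices say, such that $\alpha(G^{\boxtimes t})=k^t$ for all $t\le f(n)$ and yet $\Theta(G)>k$.*

Indeed, otherwise one could decide the problem by computing the first $f(n)$ independence numbers.

Theorem 1 concerns exact comparison with a threshold. It does not decide whether $\Theta$ can be computed to a prescribed additive error. Our $k$ is explicit but very large.

**Results used.** The proof is self-contained apart from three facts about groups.

* **(G1)** There is a finitely presented solvable group to whose word problem the halting problem many-one reduces (Kharlampovich [15]; see also [16]).
* **(G2)** Amenable groups are sofic, and free products of sofic groups are sofic (see Elek and Szabó [10]).
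* **(G3)** The word problem of the Grigorchuk group is PSPACE-complete for words given by straight-line programs [2]. This group embeds in a finitely presented amenable group [12].

**Outline.** To a word $w$ in a group we associate a graph. If $w\ne1$, the fractional Haemers bound shows that its capacity is $k$. If $w=1$, a van Kampen diagram gives a code that is too large by one element.

That code is only *directed*, in the sense of Sperner capacity [8, 11], and its alphabet grows with the diagram. Most of the paper is spent removing these two defects with one fixed auxiliary graph. We show that a large directed alphabet can be replaced by a fixed one, while a small relative surplus drops by only an absolute constant factor. Alternating this with taking powers amplifies the surplus, and then removes the directedness.

The alternation is modelled on Dinur's gap amplification [9]. Kharlampovich's group was used in related undecidability proofs by Slofstra [22] and by Kühne and Yashfe [17]. The idea that tensoring with a fixed small object can enforce unboundedly many rank inequalities appears, for matroids, in [3].

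## 2. Systems

We work with complements until Section 8. Thus $x\sim y$ means that $x$ and $y$ are distinguishable, and codes are cliques. Graphs and digraphs are finite and loopless, and a graph is regarded as a symmetric digraph.

In a product of digraphs, one tuple has an arc to another if there is an arc in *some* coordinate. For a graph $X$ we then have $\Theta(\overline X)=\sup_t\omega(X^t)^{1/t}$.

Let $\mathbb F=\mathbb F_3$. We write $\varepsilon_j$ and $\varepsilon_j^*$ for standard unit columns and rows.

### Sized graphs

A *sized graph* is a graph $X$ with a specified integer $n(X)\ge1$ such that $X$ has a clique of $n(X)$ vertices. Such cliques are called *bases*, and subsets of bases are *extendable*. We put $n(X\times Y)=n(X)n(Y)$.

Call $X$ *overfull* if $\omega(X)>n(X)$. The product of an overfull graph and a sized graph is overfull. We use the following fact with the factors in either order.

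**(E)** *If $T$ is extendable in $X$, and $S_x$ is extendable in $Y$ for each $x\in T$, then $\bigcup_{x\in T}\{x\}\times S_x$ is extendable in $X\times Y$.*

To see this, extend $T$ to a basis, and above each of its elements choose a suitable basis of $Y$.

An $(M,\ell)$-*representation* of a digraph $D$ assigns to each vertex $d$ matrices $U_d\in\mathbb F^{M\times\ell}$ and $\Phi_d\in\mathbb F^{\ell\times M}$ with

$$\Phi_dU_d=I,\qquad \Phi_{d'}U_d=0\quad\text{whenever }d\to d'.$$

Let $h(D)$ be the infimum of $M/\ell$. For graphs this is the fractional Haemers bound of the complement. Tensor products show that $h$ is submultiplicative. A clique of size $N$ forces $N\ell\le M$, so $\Theta(\overline X)\le h(X)$.

Call a sized graph *tight* if $h(X)\le n(X)$. Products of tight graphs are tight, and a tight graph satisfies $\Theta(\overline X)=n(X)$.

### Arrows

*Coefficient data* consist of a unital $\mathbb F$-algebra and finite subsets $\mathcal A,\mathcal N,\mathcal U$ of it with

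$$\mathbb F\subseteq\mathcal A,\qquad 0\in\mathcal N,\qquad \pm1\in\mathcal U,\qquad \mathcal N\cap\mathcal U=\emptyset .$$

An *arrow of dimension $c$* is a pair $(u,\varphi)$, where $u$ is a column and $\varphi$ is a row in $\mathcal A^c$, and $\varphi u\in\mathcal U$. Its *support* is the union of the supports of $u$ and $\varphi$. The arrows form a digraph in which

$$(u,\varphi)\to(u',\varphi')\quad\Longleftrightarrow\quad\varphi'u\in\mathcal N .$$

Arrows with disjoint supports are joined in both directions.

The *scalar* data are $\mathcal A=\mathbb F$, $\mathcal N=\{0\}$ and $\mathcal U=\{\pm1\}$. Write $\mathbb D_c$ for the digraph of scalar arrows of dimension $c$. Clearly $h(\mathbb D_c)\le c$. Scalar arrows are arrows for any coefficient data.

### Systems and their powers

Let $D$ be a digraph and $c$ a positive integer. A *system over $(D,c)$ on a sized graph $\Omega$* consists of a basis $B$ of $\Omega$, a nonempty *frame* $K\subseteq B$, and a list of $N\ge1$ *items* $(y_i,d_i)\in V(\Omega)\times V(D)$ with integer *levels* $\lambda_i$. We require:

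* **(S1)** Every $y_i$ is adjacent to every vertex of $B\setminus K$.
* **(S2)** If $i\ne j$ and $\lambda_i\le\lambda_j$, then $y_i\sim y_j$ or $d_i\to d_j$.

The *volume* is $c|K|$, the *excess* is $N-c|K|$, and the *ratio* is $N/(c|K|)$. The *depth* is the number of distinct levels.

A set of items is *extendable* if its vertices $y_i$ are distinct and form an extendable set. The *width* of a set of items is the least number of extendable parts into which it can be partitioned. Deleting items preserves (S1) and (S2) and does not increase the width.

**Lemma 3 (powers).** *A system over $(D,c)$ on $\Omega$ with ratio $\rho$, depth $\Delta$ and width $J$ gives a system over $(D^m,c^m)$ on $\Omega^m$ with ratio $\rho^m$, depth at most $m\Delta$ and width at most $J^m$.*

*Proof.* Renumber the levels as $1,\dots,\Delta$. Use the basis $B^m$, the frame $K^m$, and all $m$-tuples of items, with the sum of the levels as the new level. Then (S1) and the numerical claims are immediate.

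Let $\mathbf i\ne\mathbf j$ be tuples, with the level of $\mathbf i$ at most that of $\mathbf j$. Either $\lambda_{i_t}<\lambda_{j_t}$ for some $t$, or the levels agree in every coordinate. In both cases some $t$ has $i_t\ne j_t$ and $\lambda_{i_t}\le\lambda_{j_t}$. That coordinate gives (S2). ∎

## 3. Interchangeable vertices

Let $R$ be the orthogonality graph of Peres's 24 lines [20], taken in $\mathbb F^4$. They are spanned by the vectors

$$\varepsilon_i,\qquad \varepsilon_i\pm\varepsilon_j\ \ (i<j),\qquad (1,\pm1,\pm1,\pm1).$$

Write $V=V(R)$ and put $n(R)=4$. Each of these vectors has $v^{\mathsf T}v\ne0$, so $R$ is tight. Set

$$s_0=\varepsilon_1-\varepsilon_2,\qquad s_1=\varepsilon_2-\varepsilon_3,\qquad s_2=\varepsilon_3-\varepsilon_4 .$$

Note that $s_0\sim s_2$.

Call a list of pairs $(v_i,\delta_i)$, each consisting of a vertex and an arrow, *triangular* if $i<j$ implies $v_i\sim v_j$ or $\delta_i\to\delta_j$.

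**Lemma 4.** *Let $(s,s')$ be $(s_0,s_1)$ or $(s_1,s_2)$. There is a triangular list of 240 pairs in $V\times V(\mathbb D_{60})$ with a marked entry $(s,(\varepsilon_1,\varepsilon_1^*))$, which remains triangular when the vertex of this entry is changed to $s'$.*

*Proof.* A cyclic permutation of the coordinates is an automorphism of $R$, so we may take $(s,s')=(s_0,s_1)$.

**Step 1: linear relations.** Let $X=\begin{pmatrix}0&1\\1&0\end{pmatrix}$ and $Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix}$. Consider the Mermin–Peres square [19, 20]:

$$\begin{matrix}X\otimes I&I\otimes X&X\otimes X\\ I\otimes Z&Z\otimes I&Z\otimes Z\\ X\otimes Z&Z\otimes X&XZ\otimes ZX\end{matrix}$$

Its entries are symmetric involutions. Together with $I$ they form a basis of the space $\mathrm{Sym}$ of symmetric $4\times4$ matrices. In each row or column the entries commute, and the product of two is $\pm$ the third.

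The common eigenlines of the entries of a row or column form a basis of $R$, which we call a *context*. The six contexts partition $V$. For a context $L$ and one of its three entries $g$, let $g(v)$ be the eigenvalue of $g$ on $v\in L$. Let $g_L\in\mathbb F^V$ be this function extended by zero, and let $1_L$ be the indicator of $L$. These 24 functions form a basis of $\mathbb F^V$.

Put $p_v=vv^{\mathsf T}/(v^{\mathsf T}v)$, and define $\iota:\mathbb F^V\to\mathrm{Sym}$ by $\iota(f)=\sum_vf(v)p_v$. Then $\iota(1_L)=I$ and $\iota(g_L)=g$. Let $E=\iota^{-1}(\mathbb FI)$, and define $\tau\in E^*$ by $\iota(f)=\tau(f)I$.

The space $E$ has dimension 15. A basis consists of the six functions $1_L$ and the nine functions $z_g=g_L-g_{L'}$, where $L$ and $L'$ are the row and column contexts of $g$. Let $z_g^*\in E^*$ be the dual basis element corresponding to $z_g$. For $w\in L$ put

$$z_{g,w}=z_g-g(w)(1_L-1_{L'}).$$

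Eigenvectors of $g$ with different eigenvalues are orthogonal. Therefore

$$z_{g,w}(v)=0\ \text{ if }v\not\sim w,\qquad \tau(z_{g,w})=0,\qquad z_{g'}^*(z_{g,w})=\delta_{gg'}.\tag{1}$$

Here and below, $v\not\sim w$ includes the case $v=w$.

**Step 2: quadratic relations.** Identify $\mathbb F^V\otimes\mathbb F^V$ with $\mathbb F^{V\times V}$, and put $\mu(C)=\sum_{v,w}C(v,w)p_vp_w$. Let $O$ be the space of functions supported on adjacent pairs. We claim that

$$\ker\mu=O+(\ker\iota\otimes\mathbb F^V)+(\mathbb F^V\otimes\ker\iota).\tag{2}$$

The right side lies in $\ker\mu$. Products of two symmetric matrices span all $4\times4$ matrices, so $\mu$ has rank 16. It therefore suffices to show that $\mathrm{Sym}\otimes\mathrm{Sym}$, modulo the image of $O$, has dimension at most 16.

Suppose that $g,j$ are entries of $L$ and that $j,g'$ are entries of $L'$, where we also allow $I$. The function $g(v)(j(v)-j(w))g'(w)$ on $L\times L'$ lies in $O$. Hence $gj\otimes g'\equiv g\otimes jg'$ in the quotient. In particular, if $g$ and $g'$ share a context, or one of them is $I$, then $g\otimes g'\equiv gg'\otimes I$. Such tensors span at most 10 dimensions.

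There remain 36 ordered pairs $(g,g')$ lying in different rows and columns. For each there are two choices of an entry $j$ as above, and $g\otimes g'\equiv gj\otimes jg'$. Up to sign, the new pair is again one of the 36. One choice keeps the row of $g$ and moves $g'$ to the third row. The other keeps the row of $g'$ and moves $g$ to the third row.

Each equivalence class thus meets all six ordered pairs of distinct rows. So there are at most six classes, which proves (2).

Fix a context $L_0$. Suppose that $\iota(f)+\iota(f')+\mu(C)=0$. Applying (2) to $1_{L_0}\otimes f+f'\otimes1_{L_0}+C$ gives elements $A_w,B_v\in E$, for $v,w\in V$, such that

$$\tau(A_w)=f(w),\qquad\tau(B_v)=f'(v),\qquad A_w(v)+B_v(w)+C(v,w)=0\ \text{ if }v\not\sim w.\tag{3}$$

**Step 3: an identity in characteristic 3.** Let $e=\varepsilon_4$, $u=(1,1,1,0)^{\mathsf T}$ and $u'=(1,1,-1,0)^{\mathsf T}$. The three vertices in $W=\{e,e+u,e-u\}$ are adjacent to both $s_0$ and $s_1$. The span of their projections contains $ee^{\mathsf T}$ and $P=ue^{\mathsf T}+eu^{\mathsf T}$.

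The vectors $u,u'$ are isotropic, have inner product 1, and are orthogonal to $s_0$ and $e$. Hence $I=p_{s_0}+ee^{\mathsf T}+uu'^{\mathsf T}+u'u^{\mathsf T}$. With $Q=u'e^{\mathsf T}+eu'^{\mathsf T}$, this reads

$$-ee^{\mathsf T}+(p_{s_0}-I)+QP+PQ=0 .$$

Choose $\xi,\xi_0\in\mathbb F^V$ supported on $W$ with $\iota(\xi)=P$ and $\iota(\xi_0)=-ee^{\mathsf T}$. Choose $\eta$ with $\iota(\eta)=Q$. Apply (3) twice:

* with $(f,f',C)=(\xi,-\xi,0)$, obtaining $A_w,B_v$;
* with $(f,f',C)=(\xi_0,\ 1_{\{s_0\}}-1_{L_0},\ \eta\otimes\xi+\xi\otimes\eta)$, obtaining $A'_w,B'_v$.

**Step 4: the list.** Our columns lie in the 60-dimensional space $E\oplus E\oplus E^*\oplus E^*$, and our rows lie in its dual $E^*\oplus E^*\oplus E\oplus E$. Write $\hat v\in E^*$ for evaluation at $v$, and $L(v)$ for the context containing $v$.

List the following six groups in order, with any order inside each group. In groups 2–5 the vertex runs over $V$. In groups 1 and 6, $g$ runs over the nine entries, the vertex runs over the row context of $g$, and both choices of summand are used.

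| Group | Vertex | Column | Row |
|---|---|---|---|
| 1 | $w$ | $z_{g,w}$ in summand 1 or 2 | $z_g^*$ in the same summand |
| 2 | $w$ | $(0,-A_w,0,\hat w)$ | $(0,0,0,1_{L(w)})$ |
| 3 | $w$ | $(A_w,A'_w,\hat w,\eta(w)\tau)$ | $(0,0,1_{L(w)},0)$ |
| 4 | $v$ | $(0,1_{L(v)},0,0)$ | $(\eta(v)\tau,\hat v,B'_v,-B_v)$ |
| 5 | $v$ | $(1_{L(v)},0,0,0)$ | $(\hat v,0,B_v,0)$ |
| 6 | $v$ | $z_g^*$ in summand 3 or 4 | $z_{g,v}$ in the same summand |

There are $72+4\cdot24+72=240$ entries, and each row has value 1 on its own column. We must check that a row vanishes on each earlier column whose vertex is not adjacent to its own.

Within groups 1–3, and within groups 4–6, this is immediate from the table, because distinct vertices of a context are adjacent. For a column in group 1 or a row in group 6, it follows from (1). In the remaining cases, for $v\not\sim w$, the products are:

* row 5, column 2: $0$;
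* row 5, column 3: $A_w(v)+B_v(w)=0$;
* row 4, column 2: $-A_w(v)-B_v(w)=0$;
* row 4, column 3: $\eta(v)\xi(w)+A'_w(v)+B'_v(w)+\xi(v)\eta(w)=0$.

So the list is triangular.

Now take the column $u_0=(0,1_{L_0},\tau,0)$ and the row $\varphi_0=(0,\tau,0,0)$, so that $\varphi_0u_0=1$. On the columns of groups 1, 2, 3, the row $\varphi_0$ has values $0$, $-\xi(w)$, $\xi_0(w)$. On $u_0$, the rows of groups 4, 5, 6 have values $1_{\{s_0\}}(v)$, $-\xi(v)$, $0$.

Delete the entry of group 4 with vertex $s_0$. All remaining nonzero values occur at vertices of $W$. We can therefore insert $(u_0,\varphi_0)$ between groups 3 and 4, with either vertex $s_0$ or $s_1$. A change of basis turns this arrow into $(\varepsilon_1,\varepsilon_1^*)$. ∎

## 4. Folding a grid into bounded dimension

A *grid system with block size $w$* is a system over the arrows of dimension $c=n_1n_2w$, for some coefficient data, with the following extra structure.

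The coordinates are the pairs $(\beta,j)$, where $\beta\in[n_1]\times[n_2]$ is a *block* and $j\in[w]$. Every item has a *position* $(x_1,x_2)\in[n_1]\times[n_2]$, and its arrow is supported on blocks in $\{x_1,x_1+1\}\times\{x_2,x_2+1\}$. The *local width* is the largest width of the set of items at one position.

Put $\kappa=10^{-6}$.

**Lemma 5 (folding).** *Suppose a grid system on $\Omega$ has block size $w$, ratio $1+\gamma>1$, depth $\Delta$ and local width at most $J$. Then there is a system on $\Omega\times R^{n_1+n_2}$, over the arrows of dimension $57600w$ for the same coefficient data, with*

$$\text{ratio}\ge1+\kappa\gamma,\qquad\text{depth}\le\Delta+57600,\qquad\text{width}\le16J+10^6w .$$

*Proof.* **Rooms and sites.** Let $B_R=\{\varepsilon_1\pm\varepsilon_2,\varepsilon_3\pm\varepsilon_4\}$, a basis of $R$ containing $s_0$ and $s_2$. In $R^n$, let *room $i$* be the copy of $R$ formed by the words

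$$(s_2,\dots,s_2,v,s_0,\dots,s_0),\qquad v\in V\text{ in place }i .$$

Its words with $v=s_0,s_1,s_2$ are called $\sigma_{2i-2},\sigma_{2i-1},\sigma_{2i}$. This naming is consistent between consecutive rooms. A word of $B_R^n$ outside a room is adjacent to the whole room. Rooms $i$ and $i'\ge i+2$ are completely joined, because of place $i+1$.

Now let $Y=R^{n_1}\times R^{n_2}$, with basis $B_Y=B_R^{n_1+n_2}$. The *room* $Y_\beta$ of a block $\beta=(x_1,x_2)$ is the product of rooms $\lceil x_1/2\rceil$ and $\lceil x_2/2\rceil$. The *site* of a position $(x_1,x_2)$ is $(\sigma_{x_1},\sigma_{x_2})$. The *colour* of a block or position is its residue in $(\mathbb Z/4)^2$.

These objects have three properties.

* **(R1)** Each $Y_\beta$ contains 16 elements of $B_Y$ and is completely joined to the others.
* **(R2)** Rooms of distinct blocks of one colour are completely joined, and hence disjoint. A set with at most one vertex from each of these rooms is extendable: in $B_Y$, replace the part inside each room by a basis of that room containing the chosen vertex.
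* **(R3)** An item whose support meets $\beta=(x_1,x_2)$ has one of the four sites in $\{\sigma_{x_1-1},\sigma_{x_1}\}\times\{\sigma_{x_2-1},\sigma_{x_2}\}\subseteq Y_\beta$. There is a triangular list $\mathcal L_\beta$ of 57600 pairs in $Y_\beta\times V(\mathbb D_{3600})$ with a marked entry, whose arrow is $(\varepsilon_1,\varepsilon_1^*)$ and whose vertex may be any of these four sites.

For (R3), take the product of two lists from Lemma 4, tensor the arrows, and order the entries lexicographically. Mark the product of the two marked entries. Any other entry differs from it in a first coordinate, and Lemma 4 applies in that coordinate.

**The construction.** Let $K_Y=B_Y\cap\bigcup_\beta Y_\beta$. Use the basis $B\times B_Y$ and the frame $K\times K_Y$. The new coordinates are the triples $(\zeta,j,l)$, where $\zeta$ is a colour, $j\in[w]$ and $l\in[3600]$. There are three kinds of items.

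1. *Old items.* Replace $y_i$ by $(y_i,\text{site})$. Move each coordinate $(\beta,j)$ in the support of its arrow to $(\text{colour}(\beta),j,1)$. This map is injective on that support.
2. *Auxiliary items.* For every block $\beta$, every $j\in[w]$, every $y\in K$ and every unmarked entry $(v,\delta)$ of $\mathcal L_\beta$, take the vertex $(y,v)$. Its arrow is $\delta$, placed on the coordinates $(\text{colour}(\beta),j,\cdot)$.
3. *Spare items.* For every coordinate $(\zeta,j,l)$, every $y\in K$ and every $v\in K_Y$ lying in no room of a block of colour $\zeta$, take the vertex $(y,v)$. Its arrow is $(\varepsilon_{\zeta,j,l},\varepsilon^*_{\zeta,j,l})$.

The construction in Lemma 4 puts the marked entry at the same index in all the lists. Give auxiliary items their list index as their level. Insert the old levels, in order, at the marked index. Put the spare items on one final level. This gives the depth bound, and (S1) follows from (R1).

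**Verification of (S2).** Only pairs whose arrows share a coordinate need attention.

If one item is spare, the two vertices are adjacent. This follows from (R1), or from the fact that $B\times B_Y$ is a clique when both items are spare.

Otherwise, each shared coordinate comes, for each of the two items, from a block whose room contains the $Y$-vertex of that item. If the two blocks differ, the vertices are adjacent by (R2). So assume that they agree for every shared coordinate. There are three cases.

* For two old items, the product of row and column is unchanged, so the original (S2) applies.
* For two auxiliary items, either the elements of $K$ differ and are adjacent, or the triangularity of $\mathcal L_\beta$ applies.
* For one item of each kind, the only shared coordinate has $l=1$. By (R3), either the $Y$-vertices are adjacent, or the relevant entry of the auxiliary column or row is zero.

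**Counting.** Fix $y\in K$, $j\in[w]$ and a colour with $t$ blocks. The number of corresponding auxiliary and spare items is

$$57599\,t+3600(|K_Y|-16t)=3600|K_Y|-t.$$

Summing, the number of added items equals the new volume minus the old volume. So the excess is unchanged. Since $|K_Y|\le16n_1n_2$, the volume grows by a factor of at most $57600\cdot16<10^6$. This gives the ratio bound.

Finally, apply (R2) and (E). The old items whose positions have a given colour have width at most $J$. The auxiliary items with a given colour, $j$ and list index form an extendable set. So do the spare items with a given coordinate. The total width is at most $16J+16w(57599+3600)\le16J+10^6w$. ∎

## 5. Absorbing a digraph into a graph

For a digraph $D$ and positive integers $c,J$, we define a sized graph $\Sigma(D,c,J)$ of size $8J+2c$.

Its *core* has vertices $e_\nu$, $a_{d,\nu}$ and $b_{d,\nu}$, where $d\in V(D)$ and $\nu\in[J]\times[8]$. We call $\nu$ the *tag*. The edges of the core are as follows.

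* Vertices with different tags are adjacent, except that $a_{d,\nu}$ and $b_{d',\nu'}$ are adjacent only if $d\to d'$.
* Among vertices with the same tag, the only edges are $a_{d,\nu}\sim b_{d,\nu}$.

For each clique $Q$ of the core with $|Q|<8J+2c$, add $8J+2c-|Q|$ new vertices, adjacent just to each other and to $Q$. Every core clique with distinct tags is then extendable.

Core cliques have at most $16J$ vertices. So for fixed $c$ and $J$, the graph can be built from $D$ in polynomial time.

**Lemma 6.** *If $h(D)\le c$, then $\Sigma(D,c,J)$ is tight.*

*Proof.* Take an $(M,\ell)$-representation of $D$ with $M/\ell$ arbitrarily close to $c$. After padding with zeros, we may assume $M\ge c\ell$.

On $\mathbb F^M\oplus\mathbb F^M\oplus\bigoplus_\nu\mathbb F^\ell$, let $S$ be the matrix that swaps the first two summands and fixes the rest. Let $I_\nu$ be the inclusion of the summand $\nu$. Assign the column matrices

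$$e_\nu\mapsto(0,0,I_\nu),\qquad a_{d,\nu}\mapsto(U_d,0,I_\nu),\qquad b_{d,\nu}\mapsto(0,\Phi_d^{\mathsf T},-I_\nu),$$

and pair each column matrix $C$ with the row matrix $C^{\mathsf T}S$. The pairing of $b_{d',\nu'}$ with $a_{d,\nu}$ is $\Phi_{d'}U_d-\delta_{\nu\nu'}I$. It follows that this represents the core.

For a core clique $Q$, the idempotent $I-\sum_{x\in Q}C_xC_x^{\mathsf T}S$ has rank

$$2M+8J\ell-|Q|\ell\ \ge\ (8J+2c-|Q|)\ell.$$

Factor it as $U\Phi$ with $\Phi U=I$. Blocks of $\ell$ columns of $U$, with the matching rows of $\Phi$, represent the vertices added for $Q$. Hence $h(\Sigma(D,c,J))\le8J+2M/\ell$. ∎

In the next lemma, the new ratio depends on neither $D$ nor $c$. This is what makes amplification possible.

**Lemma 7 (absorption).** *Consider a system over $(D,c)$ on $\Omega$ with ratio $\rho$ and depth $\Delta$. Suppose its items are partitioned into extendable parts, with item $i$ in part $\chi_i\in[J]$. For every $r\ge1$ there is a scalar grid system with block size 2 on $\Omega\times\Sigma(D,c,J)$, with ratio*

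$$1+\frac{\frac r{r+1}\rho-1}{1+4\rho},$$

*depth at most $16r\Delta+1$, and local width at most $32J$. If $d_i$ depends only on $\chi_i$, the local width is at most 32.*

*Proof.* **The frame.** Extend $T_\chi=\{y_i:\chi_i=\chi\}$ to a basis $B_\chi$ of $\Omega$. Let $Q_0$ be the set of $2c$ vertices added for the clique of all $e_\nu$. The new basis and frame are

$$B'=(B\times Q_0)\cup\bigcup_{\chi,t}B_\chi\times\{e_{(\chi,t)}\},\qquad K'=(K\times Q_0)\cup\bigcup_{\chi,t}T_\chi\times\{e_{(\chi,t)}\}.$$

Thus $|K'|=2c|K|+8N$. Every new item will have a vertex $(y_i,v)$, where $v$ is a core vertex with a tag of the form $(\chi_i,t)$. Every such vertex is adjacent to all of $B'\setminus K'$, which gives (S1).

**Phases.** Use the grid $[r+1]\times[1]$, with coordinates $f_x,g_x$ in block $x$. There are $r$ rounds. Round $x$ consists of four *phases*, each with a *leading letter* and three distinct coordinates $(o,p,q)$:

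| Phase | Leading letter | $o$ | $p$ | $q$ |
|---|---|---|---|---|
| 1 | $a$ | $f_x$ | $f_{x+1}$ | $g_x$ |
| 2 | $b$ | $g_x$ | $g_{x+1}$ | $f_x$ |
| 3 | $a$ | $f_{x+1}$ | $g_x$ | $g_{x+1}$ |
| 4 | $b$ | $g_{x+1}$ | $f_x$ | $f_{x+1}$ |

The *type* $t\in[8]$ of a phase records its number and the parity of $x$. Distinct phases of one type use disjoint sets of coordinates.

Maintain two sets of coordinates, initially $F_a=\{f_1\}$ and $F_b=\{g_1\}$. Each phase adds $p$ to the set of its leading letter. Before round $x$, the sets $F_a$ and $F_b$ consist of all earlier blocks together with $f_x$ and $g_x$, respectively. The table shows that just before a phase led by $a$,

$$o\in F_a\setminus F_b,\qquad q\in F_b\setminus F_a,\qquad p\notin F_a.\tag{4}$$

The same holds with $a$ and $b$ exchanged.

**Items.** For each phase, of type $t$ say, and each old item $i$, create four items. Their $\Omega$-vertex is $y_i$, and their core vertices have the tag $\nu=(\chi_i,t)$. In a phase led by $a$ they are:

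| Slot | Core vertex | Column | Row |
|---|---|---|---|
| 1 | $a_{d_i,\nu}$ | $\varepsilon_o+\varepsilon_p$ | $\varepsilon_o^*$ |
| 2 | $e_\nu$ | $\varepsilon_o$ | $\varepsilon_o^*-\varepsilon_p^*$ |
| 3 | $e_\nu$ | $\varepsilon_q-\varepsilon_p$ | $\varepsilon_q^*$ |
| 4 | $b_{d_i,\nu}$ | $\varepsilon_q$ | $\varepsilon_p^*+\varepsilon_q^*$ |

In a phase led by $b$, exchange the letters $a$ and $b$. The arrows in the four slots satisfy

$$1\to2,\quad1\to3,\quad2\to3,\quad2\to4,\quad3\to4,\quad4\to1.\tag{5}$$

Order the levels lexicographically by (phase, $\pm\lambda_i$, slot), with the phases in time order. The sign is $+$ in phases led by $a$ and $-$ in phases led by $b$.

On one final level, add a *spare* item with vertex $(y_i,e_{(\chi_i,t)})$ and arrow $(\varepsilon_l,\varepsilon_l^*)$ for every $i$, every type $t$, and every coordinate $l$ that no phase of type $t$ uses.

**Verification of (S2).** Take two distinct new items arising from old items $i$ and $j$, the first having level at most that of the second. We may assume $y_i\not\sim y_j$. Then either $i=j$ or $\chi_i\ne\chi_j$.

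*Case 1: the letters are not one $a$ and one $b$.* If the tags differ, the core vertices are adjacent. If the tags agree, then $i=j$ and the types agree. Either both items belong to one phase and (5) applies, or their arrows have disjoint supports.

*Case 2: one $a$ and one $b$, in different phases.* By (4), the column of every $a$-item is supported in $F_a$ as it stands after that item's phase. The row of every $b$-item vanishes on $F_a$ as it stands before that item's phase. So there is an arc from any $a$-item to any $b$-item of a later phase. The reverse order follows in the same way, using $F_b$.

*Case 3: one $a$ and one $b$, in the same phase.* If the first item is in slot 4, use the arc $4\to1$. Suppose it is in slot 1.

* If $i=j$, the core vertices are $a_{d_i,\nu}$ and $b_{d_i,\nu}$, which are adjacent.
* If $i\ne j$ and the phase is led by $a$, then $\lambda_i\le\lambda_j$, so $d_i\to d_j$. The $a$-vertex of $i$ is adjacent to the $b$-vertex of $j$.
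* If $i\ne j$ and the phase is led by $b$, then $\lambda_j\le\lambda_i$, so $d_j\to d_i$. The $b$-vertex of $i$ is adjacent to the $a$-vertex of $j$.

**Counting.** The dimension is $c'=2(r+1)$. For each $i$, a phase contributes four items on three coordinates. So there are $N(8c'+4r)$ items, and the new ratio minus one is

$$\frac{N(8c'+4r)}{c'(2c|K|+8N)}-1=\frac{4r\rho-2c'}{c'(2+8\rho)}=\frac{\frac r{r+1}\rho-1}{1+4\rho}.$$

The depth bound is clear.

Give position $(x,1)$ to the items of round $x$ and to the spare items in block $x$. These form at most 32 families indexed by $i$: sixteen from phases and slots, and at most sixteen from types and coordinates.

Within a family, the items with a fixed value of $\chi_i$ form an extendable set, by (E). Now suppose that $d_i$ depends only on $\chi_i$. Then the family has vertex set $\bigcup_\chi T_\chi\times\{v_\chi\}$, where the $v_\chi$ have the same letter and distinct tags. They form an extendable clique, so by (E) the whole family is extendable. ∎

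## 6. Amplification

Fix the constants

$$c_1=57600\cdot5,\quad J_1=16\cdot15+5\cdot10^6,\quad c_0=57600\cdot2,\quad J_0=512J_1+2\cdot10^6 .$$

Put $D_0=\mathbb D_{c_0}$. A system is *standard* if it is over $(D_0,c_0)$ and has width at most $J_0$. Fix an integer $m\ge24/\kappa$ so large that

$$\Lambda:=\tfrac18(1+\kappa/12)^m>2\cdot10^5\,m .$$

Let $\Sigma_0=\Sigma\big(D_0^m,\ c_0^m,\ (J_0|V(D_0)|)^m\big)$. It is tight by Lemma 6.

Let $S_0$ be the graph on $V(D_0^m)$ in which $d\sim d'$ when both $d\to d'$ and $d'\to d$. Give it size $c_0^m$. The tuples of unit arrows form a basis, and $S_0$ is tight because $h(S_0)\le h(D_0^m)\le c_0^m$.

Our fixed auxiliary graph is the tight graph

$$H=R\times\Sigma_0\times S_0 .$$

**Proposition 8.** *If $\Omega$ carries a standard system with ratio greater than 1, then some power of $\Omega\times H$ is overfull.*

*Proof.* We first define an operation called *compression*. Take a system over $(D_0^m,c_0^m)$ with width at most $J_0^m$, ratio $\rho$ and depth $\Delta$. Let $r$ satisfy $\frac r{r+1}\rho>1$.

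Refine the partition into extendable parts according to the value of $d_i$. Apply Lemma 7 with the graph $\Sigma_0$, obtaining local width at most 32. Then apply Lemma 5. The result is a standard system with

$$\text{ratio}\ge1+\kappa\,\frac{\frac r{r+1}\rho-1}{1+4\rho},\qquad\text{depth}\le16r\Delta+57601.\tag{6}$$

Compression multiplies the underlying graph by $\Sigma_0$ and a power of $R$.

**Stage 1: increasing the ratio.** Given a standard system with ratio $1+\gamma>1$, take its $m$-th power. This has ratio $\rho\ge1+m\gamma$, so

$$\frac{\rho-1}{1+4\rho}\ge\frac{1-1/\rho}{5}\ge\frac{\min(m\gamma,1)}{10}.$$

Compress it with $r$ sufficiently large. By (6), we get a standard system whose ratio is at least

$$1+\frac\kappa{12}\min(m\gamma,1)\ \ge\ 1+\min\Big(2\gamma,\frac\kappa{12}\Big).$$

After finitely many repetitions, the ratio is at least $1+\kappa/12$.

**Stage 2: decreasing the depth.** Take a standard system with ratio at least $1+\kappa/12$ and depth $\Delta$. Its $m$-th power has ratio at least $8\Lambda$ and at most $m\Delta$ levels. Keep only the $\lceil m\Delta/\Lambda\rceil$ most populated levels. The remaining system has ratio at least 8.

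If $m\Delta>\Lambda$, this system has depth at most $2m\Delta/\Lambda$. Compress it with $r=1$. The ratio bound in (6) increases with $\rho$, so we get a standard system with ratio at least $1+\kappa/11$ and depth at most

$$10^5\cdot\frac{2m\Delta}{\Lambda}<\Delta .$$

We can therefore repeat this step until $m\Delta\le\Lambda$. The selection then leaves a system over $(D_0^m,c_0^m)$ with ratio at least 8 and a *single level*. It lives on a product $\Omega'$ of copies of $\Omega$, $\Sigma_0$ and $R$.

**Stage 3: the clique.** With a single level, (S2) applies to every pair of items in both orders. So the $N$ items form a clique in $\Omega'\times S_0$. By (S1), we may add the product of $B\setminus K$ with a basis of $S_0$. The resulting clique has

$$N+c_0^m(|B|-|K|)>c_0^m|B|=n(\Omega'\times S_0)$$

vertices. Multiplying by further copies of $\Omega$, $R$, $\Sigma_0$ and $S_0$ gives an overfull power of $\Omega\times H$. ∎

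## 7. Encoding the word problem

A *table* $\mathcal T$ consists of a finite alphabet $A$, two distinct letters $1,z\in A$, and a set of rules $a_1a_2=a_3$ with $a_i\in A$. The rules must include $a1=a$ and $1a=a$ for all $a$. The table presents a monoid in which the letter 1 is the identity.

In the free $\mathbb F$-algebra on $A\setminus\{1\}$, put

$$\mathcal A=\{0\}\cup\pm A,\qquad \mathcal N=\{0\}\cup\{\pm(a_1a_2-a_3):a_1a_2=a_3\text{ is a rule}\},\qquad\mathcal U=\pm A\cup\{\pm(z-1)\}.$$

We require that no single rule reads $z=1$ or $1=z$ in this algebra. Then $\mathcal N\cap\mathcal U=\emptyset$, so these are coefficient data. Let $D_{\mathcal T}$ be their digraph of arrows of dimension $c_1$, and put

$$G_{\mathcal T}=\Sigma(D_{\mathcal T},c_1,J_1),\qquad X_{\mathcal T}=G_{\mathcal T}\times H,\qquad k=n(X_{\mathcal T})=(8J_1+2c_1)\,n(H).$$

The integer $k$ does not depend on $\mathcal T$. Since $c_1$, $J_1$ and $H$ are fixed, $X_{\mathcal T}$ can be computed from $\mathcal T$ in polynomial time.

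**Proposition 9.** *If $\mathcal T$ presents a sofic group in which $z$ has infinite order, then $X_{\mathcal T}$ is tight.*

*Proof.* Soficity gives a sequence of maps $\pi$ from the group to symmetric groups $\mathrm S_\ell$, with $\pi(1)$ the identity, that has two properties. For fixed $g,g'$, the permutations $\pi(g)\pi(g')$ and $\pi(gg')$ differ on $o(\ell)$ points. For fixed $g\ne1$, the permutation $\pi(g)$ has $o(\ell)$ fixed points.

Substitute the corresponding permutation matrices for the letters. Every element of $\mathcal N$ then has rank $o(\ell)$. Each fixed positive power of $\pi(z)$ has $o(\ell)$ fixed points, so $\pi(z)$ has $o(\ell)$ cycles. Hence $z-1$, and with it every element of $\mathcal U$, has rank $\ell-o(\ell)$.

Each arrow $d$ now gives maps $U_d:\mathbb F^\ell\to\mathbb F^{c_1\ell}$ and $\Phi_d:\mathbb F^{c_1\ell}\to\mathbb F^\ell$. The space $\bigcap_{d':\,d\to d'}\ker(\Phi_{d'}U_d)$ has codimension $o(\ell)$. Inside it, choose a subspace on which $\Phi_dU_d$ is injective, of a dimension $\ell'=\ell-o(\ell)$ common to all $d$.

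Restrict $U_d$ to this subspace, and compose $\Phi_d$ with a left inverse of the restricted map $\Phi_dU_d$. This gives a $(c_1\ell,\ell')$-representation of $D_{\mathcal T}$. Thus $h(D_{\mathcal T})\le c_1$. By Lemma 6, $G_{\mathcal T}$ is tight, and so is $X_{\mathcal T}$. ∎

**Proposition 10.** *If $z=1$ in the monoid presented by $\mathcal T$, then some power of $X_{\mathcal T}$ is overfull.*

*Proof.* **A diagram.** Pad a derivation of $z=1$ with copies of the letter 1. We obtain words

$$W_1=z1\cdots1,\quad W_2,\quad\dots,\quad W_{n_2}=1\cdots1$$

of a common length $n_1-1$. Consecutive words differ by exchanging two adjacent letters $(a_1,a_2)$ with $(a_3,1)$, in one direction or the other, for some rule $a_1a_2=a_3$. The rules $1a=a$ allow the padding to be moved freely.

Take the grid with vertex set $[n_1]\times[n_2]$. Direct each horizontal edge from $(x+1,j)$ to $(x,j)$, and label it with the $x$-th letter of $W_j$. Between consecutive rows, direct all vertical edges from the row containing $(a_3,1)$ to the row containing $(a_1,a_2)$. Give the label $a_2$ to the vertical edge between these two letters, and the label 1 to the others.

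Each square is now bounded by two directed paths $(e_1,e_2)$ and $(e_3,e_4)$ with the same endpoints. Writing $g_i$ for the label of $e_i$, we have

$$g_2g_1-g_4g_3\in\mathcal N.\tag{7}$$

All boundary edges have label 1, except for one edge $e$ with label $z$. Take a second copy of the directed grid with all labels 1. Glue the two copies along their boundaries, but keep $e$ and its copy $e'$ as distinct parallel edges.

The result is a sphere made of squares and one two-sided cell bounded by $e$ and $e'$. Euler's formula gives

$$\#\text{squares}+\#\text{vertices}=\#\text{edges}+1.\tag{8}$$

**Arrows.** Use the edges as coordinates. To a square $f$ assign the column

$$u_f=\varepsilon_{e_1}+g_1\varepsilon_{e_2}-\varepsilon_{e_3}-g_3\varepsilon_{e_4}.$$

To a vertex $v$ assign the row $\varphi_v$ whose entry is the label on each edge entering $v$, is $-1$ on each edge leaving $v$, and is 0 elsewhere. At the common endpoint of the two paths around $f$, the product $\varphi_vu_f$ is the element (7). At all other vertices it is zero. So it always lies in $\mathcal N$.

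Choose a spanning tree of the dual graph, rooted at the two-sided cell. Give each square $f$ the arrow $(u_f,\varepsilon^*_{e(f)})$, where $e(f)$ is the edge leading to its parent. List the squares with children before parents. The edge $e(f)$ then lies on no earlier square.

Next choose a spanning tree of the graph, rooted at the head $v_0$ of $e$. Give each $v\ne v_0$ the arrow $(\varepsilon_{e(v)},\varphi_v)$, where $e(v)$ joins $v$ to its parent. List the vertices after the squares, with parents before children. The edge $e(v)$ then meets no later vertex.

Give $v_0$ the arrow $(\varepsilon_e-\varepsilon_{e'},\varphi_{v_0})$. This is an arrow because $\varphi_{v_0}(\varepsilon_e-\varepsilon_{e'})=z-1\in\mathcal U$. Every other $\varphi_v$ vanishes on its column.

We now have a list of arrows with an arc from each arrow to every later one. By (8), it has one more arrow than there are coordinates.

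**A standard system.** Put each edge in the block given by its endpoint with smaller coordinates. Each block receives at most five edges. Pad every block to five coordinates, and append the unit arrow of each added coordinate to the list.

Assign positions as follows. A square gets its smallest corner. A vertex $(x_1,x_2)$ gets $(\max(x_1-1,1),\max(x_2-1,1))$. A padding arrow gets its own block. Each position receives at most $2+8+5=15$ arrows.

With distinct levels, this is a grid system on the one-vertex graph. It has block size 5, excess 1 and local width at most 15.

By Lemma 5, a power of $R$ carries a system over $(D_{\mathcal T},c_1)$ with width at most $J_1$ and ratio greater than 1. Apply Lemma 7 with the graph $G_{\mathcal T}$, taking $r$ large enough that the ratio stays above 1. Then apply Lemma 5 again.

The resulting system is scalar, has dimension $c_0$, and has width at most $16\cdot32J_1+2\cdot10^6=J_0$. So the product of $G_{\mathcal T}$ with a power of $R$ carries a standard system with ratio greater than 1. Apply Proposition 8 and multiply by further sized factors. This gives an overfull power of $G_{\mathcal T}\times H$. ∎

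## 8. Proof of Theorem 1

Fix a finitely presented amenable group $\Gamma_0$, and let $\Gamma=\Gamma_0*\langle t\rangle$ be its free product with an infinite cyclic group. By (G2), $\Gamma$ is sofic. Adding letters for inverses and for prefixes of relators gives a finite monoid presentation of $\Gamma$ by rules of the form $a_1a_2=a_3$.

Let $w$ be a word in the generators of $\Gamma_0$, given explicitly or by a straight-line program. Write a straight-line program for

$$z=wtw^{-1}t^{-1}.$$

Add a new letter and a defining rule for each step of this program, along with the rules for the letter 1. In polynomial time, this produces a table $\mathcal T$ presenting $\Gamma$.

If $w=1$ in $\Gamma_0$, then $z=1$. Otherwise $z$ has infinite order, by the normal form theorem for free products. Let $G=\overline{X_{\mathcal T}}$. Then $\alpha(G)\ge k$, and Propositions 9 and 10 give

$$w=1\ \Longrightarrow\ \Theta(G)>k,\qquad\qquad w\ne1\ \Longrightarrow\ \Theta(G)=k .$$

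Since $k$ is fixed, we can test in polynomial time whether $\alpha(G)>k$. If so, replace $G$ by the disjoint union of $C_5$ and $k-2$ isolated vertices. That graph has independence number $k$, and its strong square has an independent set of size $k^2+1$. Thus we may assume that $\alpha(G)=k$.

Taking $\Gamma_0$ from (G1) reduces the halting problem to the problem in Theorem 1. Conversely, that problem is recursively enumerable, because $\Theta(G)>k$ holds exactly when $\alpha(G^{\boxtimes t})>k^t$ for some $t$. Taking $\Gamma_0$ to be the finitely presented amenable group from (G3) proves PSPACE-hardness. ∎
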